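\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sol}{\mathcal{S}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Span}{span}

\begin{document}
\title[The critical fractional H\'enon equation]{Non-degeneracy and uniqueness of all positive radial solutions of the critical fractional H\'enon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$(-\Delta)^s u=|x|^{\alpha}u^{\frac{N+2s+2\alpha}{N-2s}}\quad\mbox{in }\R^N$$
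for $N\ge2$, $0<s<1$ and $\alpha>-2s$. We prove that it has at most one positive radial solution up to scaling, and that in the radial class this solution is non-degenerate and has Morse index one. No minimality, Morse index or decay hypothesis is made. For $\alpha>0$, earlier uniqueness and non-degeneracy results were restricted to minimizers or to solutions of Morse index one. We also show that the solution is non-degenerate among non-radial functions for all $\alpha$ outside a discrete set.
\end{abstract}
\maketitle

\section{Introduction}

A radial solution of a second order elliptic equation is determined by its value at the origin. This fact underlies the shooting method, by which Kwong \cite{Kw} and McLeod \cite{McL} proved uniqueness among all positive solutions of the nonlinear Schr\"odinger equation. For the fractional Laplacian, the fundamental theorems of Frank and Lenzmann \cite{FL} and of Frank, Lenzmann and Silvestre \cite{FLS} concern only ground states, that is, positive solutions of Morse index one. The restriction matters in applications, because a limit profile produced by a blow-up argument is usually known to be positive, while its index is unknown.

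In this paper we remove this restriction for the critical fractional H\'enon equation
\begin{equation}\label{P}
(-\Delta)^s u=|x|^{\alpha}u^{p}\quad\mbox{in }\R^N,\qquad p=p^*_{\alpha,s}:=\frac{N+2s+2\alpha}{N-2s},
\end{equation}
where $N\ge2$, $0<s<1$ and $\alpha>-2s$. By a positive solution we mean a positive function $u\in C(\R^N)\cap C^{1,1}_{loc}(\R^N\setminus\{0\})$, with $(1+|x|)^{-N-2s}u\in L^1(\R^N)$, that satisfies \eqref{P} for $x\neq0$. By \cite[Section 2]{LLZ}, these are exactly the positive continuous solutions of
\begin{equation}\label{Riesz}
u(x)=c_{N,s}\int_{\R^N}\frac{|y|^\alpha u(y)^p}{|x-y|^{N-2s}}\,dy,
\end{equation}
where $c_{N,s}|x|^{2s-N}$ is the fundamental solution of $(-\Delta)^s$. Put
$$\sigma:=\frac{N-2s}{2},\qquad \alpha^*:=\frac{2s(N-1)}{1-2s}\ \mbox{ if }s<\tfrac12,\qquad \alpha^*:=\infty\ \mbox{ if }s\ge\tfrac12 .$$
A positive radial solution exists for $-2s<\alpha<\alpha^*$ (Barrios and Quaas \cite{BQ}; see also \cite{MN} for $\alpha<0$). Li, Lu and Zhang \cite{LLZ} have recently shown that there is no positive solution for $\alpha\ge\alpha^*$.

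What is known about uniqueness depends on the sign of $\alpha$. For $\alpha=0$ the solutions are explicit (see \cite{CLO}), and their non-degeneracy is due to D\'avila, del Pino and Sire \cite{DDS}. For $\alpha<0$, Musina and Nazarov \cite{MN} proved uniqueness and non-degeneracy of finite energy positive solutions, and De Nitti, Glaudo and K\"onig \cite{DGK} extended the non-degeneracy to equations with an attractive Hardy term. These arguments use that $|x|^\alpha u^{p-1}$ decreases in $|x|$, which is false for every $\alpha>0$. For $\alpha>0$, the closest work is that of Alarc\'on, Barrios and Quaas \cite{ABQ}. It states radial non-degeneracy for solutions of Morse index one and, when $N\ge3$, uniqueness within that class. Ao, DelaTorre and Gonz\'alez \cite{ADG} treat radial minimizers of the related fractional Caffarelli--Kohn--Nirenberg inequality.

Index hypotheses have been removed for some other one-dimensional equations. For $(-\Delta)^su+u=u^p$ this was done by Fall and Weth \cite{FW} when $p=2$, and by Jiang, Zeng and Zhou \cite{JZZ} in part of the range $p\le\frac{1+s}{1-s}$. Su, Zhang and Zhang \cite{SZZ} did it for a mixed local and nonlocal operator with $s\ge\frac12$.

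\medskip

Given a positive radial solution $U$ of \eqref{P}, we consider the linearized operator
$$\mathfrak L_U:=(-\Delta)^s-p|x|^\alpha U^{p-1}$$
as a quadratic form on the homogeneous space $\dot H^s(\R^N)$. Its Morse index on a subspace is the largest dimension on which the form is negative definite there. Our first result is the following.

\begin{theorem}\label{T1}
Let $N\ge2$, $0<s<1$ and $\alpha>-2s$, and let $U$ be any positive radial solution of \eqref{P}. Then $U\in\dot H^s(\R^N)$. On $\dot H^s_{\rm rad}(\R^N)$ the operator $\mathfrak L_U$ has Morse index one, and
$$\Ker\mathfrak L_U=\Span\{z\},\qquad z:=\sigma U+x\cdot\nabla U .$$
\end{theorem}

As in \cite{BQ,ABQ} we use the Emden--Fowler transformation $U(x)=|x|^{-\sigma}Q(\ln|x|)$. It turns \eqref{P} into
\begin{equation}\label{Q}
PQ=Q^p\quad\mbox{in }\R,
\end{equation}
where $P$ is the Fourier multiplier with symbol
\begin{equation}\label{Theta}
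\Theta(\xi)=4^s\,\frac{\big|\Gamma\big(\frac{\sigma+2s+i\xi}{2}\big)\big|^2}{\big|\Gamma\big(\frac{\sigma+i\xi}{2}\big)\big|^2}.
\end{equation}
In the notation of \cite{ABQ}, $P=\mathcal T_s+\A$, where $\A:=\Theta(0)$ is the Hardy constant. The inverse of $P$ is the convolution with a positive kernel $G$, given in \eqref{G} below. We call $Q$ a \emph{positive solution of \eqref{Q}} if it is positive and continuous, $Q=G*Q^p$, and $Q(t)\to0$ as $t\to-\infty$. Nothing is assumed at $+\infty$.

\begin{theorem}\label{T2}
Let $N\ge2$, $0<s<1$ and $p>1$, and let $Q$ be a positive solution of \eqref{Q}. Then $Q\in H^s(\R)$, the operator $\widehat{\mathfrak L}_Q:=P-pQ^{p-1}$ on $L^2(\R)$ has Morse index one, and $\Ker\widehat{\mathfrak L}_Q=\Span\{Q'\}$.
\end{theorem}

\begin{remark}
i) The even part of the non-degeneracy proof in \cite{ABQ} differentiates the solution with respect to $p$. We do not see how to justify that step before non-degeneracy is known. We therefore use no result of \cite{ABQ}, and we treat the index one case by a different argument in Proposition \ref{nondeg}.

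ii) The hypothesis $N\ge2$ is essential in Lemma \ref{kernel} ii), which is false for $N=1$. We make no claim in that dimension.
\end{remark}

These two theorems are proved together with the following uniqueness statements.

\begin{theorem}\label{T3}
Let $N\ge2$, $0<s<1$ and $p>1$. Then \eqref{Q} has at most one positive solution up to translations. After a translation, it is even and strictly decreasing on $(0,\infty)$.
\end{theorem}

\begin{theorem}\label{T4}
Let $N\ge2$, $0<s<1$ and $\alpha>-2s$. Then \eqref{P} has at most one positive radial solution up to the scaling $U\mapsto\mu^{\sigma}U(\mu\,\cdot)$, $\mu>0$. Hence, by \cite{BQ,LLZ}, it has exactly one if $\alpha<\alpha^*$ and none if $\alpha\ge\alpha^*$.
\end{theorem}

For $s=1$, Gladiali, Grossi and Neves \cite{GGN} showed that non-radial elements appear in the kernel when $\alpha$ is an even integer. Our last result is a fractional counterpart, although we do not compute the exceptional values. We write $\mathcal Y_\ell$ for the space of spherical harmonics of degree $\ell$.

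\begin{theorem}\label{T5}
Let $N\ge2$ and $0<s<1$. There is a set $\Sigma\subset[0,\alpha^*)$, without accumulation points in $[0,\alpha^*)$, with the following properties. Let $U$ be a positive radial solution of \eqref{P}, and let $\mathfrak L_U$ act on the whole of $\dot H^s(\R^N)$.
\begin{enumerate}
\item[i)] If $\alpha\notin\Sigma$, then $\Ker\mathfrak L_U=\Span\{z\}$.
\item[ii)] If $\alpha\in\Sigma$, there are a single degree $\ell\ge1$ and a function $f>0$ such that
$$\Ker\mathfrak L_U=\Span\{z\}\oplus\{f(|x|)Y(x/|x|):\ Y\in\mathcal Y_\ell\}.$$
\end{enumerate}
If $s\ge\frac12$, every degree $\ell\ge1$ occurs for some $\alpha\in\Sigma$.
\end{theorem}

Let us describe the proof. We embed \eqref{Q} in the family
\begin{equation}\label{Eb}
w=G*w_+^p+b\quad\mbox{in }\R,\qquad b\in\R,
\end{equation}
and regard the constant $b$ as an unknown. There are three steps.
\begin{itemize}
\item The relevant solutions $(w,b)$ form a single curve, parametrized by the height $h=w(0)$. The solutions of \eqref{Q} correspond to the zeros of $b(h)$.
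\item The solution given by the first zero of $b(h)$ has Morse index one. To see this, we compare it with every earlier point of the curve. The linear operator that governs the difference cannot degenerate while the two values of $b$ are distinct.
\item A solution with $b\le0$ and Morse index one is non-degenerate. It follows that $b(h)$ keeps decreasing after its first zero.
\end{itemize}
In particular, there is no continuation in $s$ or $p$, and no blow-up analysis.

The plan of starting from the lowest solution and moving upwards is that of \cite{Kw,McL}. The first step rests on a variant of the monotonicity formula of \cite{FLS}, which has its origin in \cite{CaSi}. We write it in the exponential modes used in \cite{ACDFGW}, and we apply it to differences of solutions as in \cite{MN}. That formula was used for an equation with an additive constant in \cite{CGHMV}, and for a nonlocal shooting argument in \cite{LL}. The third step uses the oscillation bound of \cite{FL,FLS} and an idea of \cite{SZZ}, namely that the quotient of an even kernel element by $-w'$ is monotone. To our knowledge, the index argument of the second step is new. So is the way in which Proposition \ref{nondeg} compensates for the lack of scale invariance of $P$.

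Section 2 contains the linear theory and the third step. In Section 3 we construct the curve and prove Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4}. Theorem \ref{T5} is proved in Section 4. Throughout, $N\ge2$, $0<s<1$, $p>1$, and $C$ denotes various positive constants.

\section{Non-degeneracy}

\subsection{Some preliminaries}

We write $\hat f(\xi)=\int_\R e^{-i\xi t}f(t)\,dt$ and recall some standard facts (see \cite{DG,ACDFGW}). The symbol $\Theta$ is comparable to $(1+\xi^2)^s$. The map $f\mapsto F=|x|^{-\sigma}f(\ln|x|)$ is an isomorphism from $H^s(\R)$ onto $\dot H^s_{\rm rad}(\R^N)$, and
\begin{equation}\label{iso}
\|(-\Delta)^{s/2}F\|_{L^2(\R^N)}^2=|\mathbb S^{N-1}|\,\langle Pf,f\rangle .
\end{equation}
Moreover $1/\Theta=\hat G$, where
\begin{equation}\label{G}
G(t)=c_{N,s}\int_{\mathbb S^{N-1}}(2\cosh t-2\vartheta_1)^{-\sigma}\,d\vartheta .
\end{equation}
In particular $\int_\R G=1/\A$ and $\Theta\ge\A$. Since $p^*_{\alpha,s}\,\sigma=\sigma+2s+\alpha$, polar coordinates turn \eqref{Riesz} for radial functions into $Q=G*Q^p$.

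\begin{lemma}\label{kernel}
Let $a_j:=\sigma+2j$ for $j\ge0$.
\begin{enumerate}
\item[i)] There are numbers $\pi_j>0$ with $\sum_j\pi_j=1/\A$ such that
$$G(t)=\sum_{j\ge0}\pi_j\,\frac{a_j}{2}\,e^{-a_j|t|}.$$
Moreover $G\in L^r(\R)$ for some $r>1$, and $e^{\eta|t|}G\in L^1(\R)$ for $\eta<\sigma$.
\item[ii)] There is an even function $m$, positive for $t\neq0$, such that
$$\int_\R m=2s\qquad\mbox{and}\qquad \frac{\xi\,\Theta'(\xi)}{\Theta(\xi)}=2s-\hat m(\xi).$$
\end{enumerate}
\end{lemma}

\begin{proof}
i) For $0\le r<1$, the mean of $|e_1-r\vartheta|^{-2\sigma}$ over $\mathbb S^{N-1}$ equals ${}_2F_1(\sigma,1-s;\frac N2;r^2)$. Thus $G(t)$ is a positive multiple of $e^{-\sigma|t|}\,{}_2F_1(\sigma,1-s;\frac N2;e^{-2|t|})$. The coefficients of this series are positive and comparable to $(1+j)^{-2s}$. All the assertions follow, with any $r>1$ such that $1/r>1-2s$.

ii) The product formula for the Gamma function gives
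$$\Theta(\xi)=\A\prod_{j\ge0}\frac{1+\xi^2/a_j^2}{1+\xi^2/(a_j+2s)^2}.$$
Since $\int_0^\infty e^{-at}\sin(\xi t)\,dt=\xi/(a^2+\xi^2)$, we get $\xi\Theta'/\Theta=2\xi\int_0^\infty\nu(t)\sin(\xi t)\,dt$, where
\begin{equation}\label{nu}
\nu(t):=\sum_{j\ge0}\big(e^{-a_jt}-e^{-(a_j+2s)t}\big)=e^{-(\frac N2-1)t}\,\frac{\sinh(st)}{\sinh t}.
\end{equation}
We have $\nu(0^+)=s$ and $\nu(\infty)=0$. Also $\nu'<0$ on $(0,\infty)$, because $N\ge2$ and $x\coth x$ is increasing. An integration by parts gives the result with $m(t)=-\nu'(|t|)$.
\end{proof}

Let $X$ be the Banach space of even continuous functions on $\R$ that have a finite limit at infinity, with the supremum norm. We work with potentials in the class
$$\W:=\{W\in X:\ W\ge0,\ W\mbox{ is nonincreasing on }[0,\infty),\ W(\infty)<\A\}.$$
For $W\in\W$ we set $L_W:=P-W$, acting on $L^2(\R)$. By Weyl's theorem its essential spectrum lies in $[\A-W(\infty),\infty)$. We denote by $\lambda_1(W)\le\lambda_2(W)$ the first two min-max values of $L_W$ on \emph{even} functions. They depend continuously on $W\in X$, and those that are nonpositive are eigenvalues, counted with multiplicity.

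\begin{lemma}\label{decay}
Let $W\in\W$. Then $f\in\Ker L_W$ if and only if $f=G*(Wf)$ and $f\in L^q(\R)$ for some $1\le q\le\infty$. In this case $f$ is continuous and decays exponentially.
\end{lemma}

\begin{proof}
For $f\in L^2(\R)$ the two equations are equivalent. Let $f\in L^q(\R)$ satisfy $f=G*(Wf)$. Since $G\in L^1\cap L^r$, finitely many applications of Young's inequality show that $f$ is bounded, and hence continuous. Fix $\theta\in(W(\infty),\A)$ and $\eta\in(0,\sigma)$ with $\theta\int Ge^{\eta|t|}<1$. As $W\le\theta$ outside a compact set, we have $|f|\le\theta\,G*|f|+Ce^{-\eta|t|}$. Iterating this inequality gives $|f|\le Ce^{-\eta|t|}$.
\end{proof}

We turn to \eqref{Eb}. Set
$$\beta(k):=k-\frac{k_+^p}{\A},\qquad k_*:=\Big(\frac{\A}{p}\Big)^{\frac1{p-1}}.$$
The function $\beta$ is strictly increasing on $(-\infty,k_*]$ and positive on $(0,k_*]$, and it attains its maximum at $k_*$. A constant $k$ solves \eqref{Eb} with $b=\beta(k)$. Any solution $w\in X$ satisfies $\beta(w(\infty))=b$. We define
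$$\Sol:=\{(w,b)\in X\times\R:\ w\mbox{ is a nonconstant solution of \eqref{Eb} and }w(\infty)<k_*\}.$$
For $w_1,w_2\in X$ we introduce the potentials
$$W[w_1,w_2]:=p\int_0^1\big(\tau w_1+(1-\tau)w_2\big)_+^{p-1}d\tau,\qquad W[w]:=W[w,w]=p\,w_+^{p-1}.$$
They depend continuously on $w_1,w_2\in X$. If $(w_1,b_1)$ and $(w_2,b_2)$ solve \eqref{Eb}, then
\begin{equation}\label{secant}
w_1-w_2=G*\big(W[w_1,w_2]\,(w_1-w_2)\big)+b_1-b_2 .
\end{equation}

\begin{lemma}\label{sym}
\begin{enumerate}
\item[i)] If $(w,b)\in\Sol$, then $w>w(\infty)$ and $w$ is nonincreasing on $[0,\infty)$.
\item[ii)] Every positive solution of \eqref{Q} has a translate $Q$ with $(Q,0)\in\Sol$ and $Q(\infty)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case i) let $\omega=w(\infty)$. From $w-\omega=G*(w_+^p-\omega_+^p)$ and convexity we get
$$(w-\omega)_-\le p\,\omega_+^{p-1}\,G*(w-\omega)_- .$$
Since $p\,\omega_+^{p-1}<\A$, this gives $w\ge\omega$. Then $w>\omega$, because $G>0$ and $w$ is not constant. In case ii) let $w$ be the given solution, and put $b=\omega=0$. In both cases $w>\omega=w(-\infty)$, so there are $R>0$ and $\theta<\A$ with $pw_+^{p-1}\le\theta$ on $(-\infty,-R]$.

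We now use moving planes. For $t\le T$ let $z_T(t)=w(2T-t)-w(t)$. Then
\begin{equation}\label{mp}
z_T(t)=\int_{-\infty}^T\big[G(t-\tau)-G(2T-t-\tau)\big]\big[w_+^p(2T-\tau)-w_+^p(\tau)\big]d\tau ,
\end{equation}
and the first bracket is positive for $t,\tau<T$. The negative part $(z_T)_-\le w-\omega$ is bounded on $(-\infty,T]$, and
\begin{equation}\label{mp2}
(z_T)_-(t)\le\int_{-\infty}^TG(t-\tau)\,pw_+^{p-1}(\tau)\,(z_T)_-(\tau)\,d\tau .
\end{equation}
Hence $z_T\ge0$ for $T\le-R$. Let $T_0$ be the supremum of the numbers $T$ such that $z_{T'}\ge0$ for all $T'\le T$. Then $w$ is nondecreasing on $(-\infty,T_0)$.

Suppose that $T_0=\infty$. This is impossible in case i), where $w$ is even and nonconstant. In case ii) monotonicity gives $w\ge w^p/(2\A)$, so $w$ has a finite limit $l>0$ at $+\infty$, and $l^{p-1}=\A$. Put $\rho=w^p$ and $\widetilde G(t)=\int_{-\infty}^tG$. Then $w(t)=\int \widetilde G(t-\tau)\,d\rho(\tau)$ and $\widetilde G(t)+\widetilde G(-t)=1/\A$. Therefore
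$$\frac{p}{p+1}\,l^{p+1}=\int_\R w\,d\rho=\frac{l^{2p}}{2\A}=\frac12\,l^{p+1},$$
which is false for $p>1$. So $T_0$ is finite.

If $z_{T_0}\not\equiv0$, then $z_{T_0}>0$ on $(-\infty,T_0)$ by \eqref{mp}. Given a small $\delta>0$, for $T>T_0$ close to $T_0$ the set $\{z_T<0\}$ then lies in $(-\infty,-R)\cup(T_0-\delta,T_0+\delta)$. By \eqref{mp2},
$$\sup(z_T)_-\le\Big(\frac\theta\A+C\int_{-\delta}^{\delta}G\Big)\sup(z_T)_- .$$
For $\delta$ small this forces $z_T\ge0$, against the definition of $T_0$. Thus $w$ is symmetric about $T_0$, which proves ii). In case i) we must have $T_0=0$, since otherwise $w$ would be periodic and hence constant.
\end{proof}

\begin{lemma}\label{odd}
Let $(w,b)\in\Sol$ and $W=W[w]$. Then $W\in\W$ and the following hold.
\begin{enumerate}
\item[i)] $w(0)>k_*$ and $\beta(w(0))\le b<\beta(k_*)$.
\item[ii)] $w\in C^1(\R)$, and $\psi:=-w'$ belongs to $\Ker L_W$ and is positive on $(0,\infty)$.
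\item[iii)] On odd functions $L_W\ge0$, and its kernel there is spanned by $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
That $W\in\W$ follows from Lemma \ref{sym}.

i) Since $w\le w(0)$, equation \eqref{Eb} gives $\beta(w(0))\le b=\beta(w(\infty))<\beta(k_*)$. As $w(0)>w(\infty)$ and $\beta$ increases strictly up to $k_*$, we must have $w(0)>k_*$.

ii) The function $w_+^p$ has bounded variation, so $w'\in L^1(\R)$, and then $\psi=G*(W\psi)$. By Lemma \ref{decay}, $\psi$ is continuous and lies in $\Ker L_W$. For $t>0$,
\begin{equation}\label{psi}
\psi(t)=\int_0^\infty\big[G(t-\tau)-G(t+\tau)\big]W(\tau)\psi(\tau)\,d\tau .
\end{equation}
The bracket is positive, and $W\psi$ is nonnegative on $(0,\infty)$ and not identically zero. So $\psi(t)>0$.

iii) On odd functions, $\sqrt W P^{-1}\sqrt W$ is the integral operator on $\{t>0:W(t)>0\}$ with the positive kernel $\sqrt{W(t)}\,[G(t-\tau)-G(t+\tau)]\sqrt{W(\tau)}$. By \eqref{psi} it fixes the positive function $\sqrt W\psi$. By the Schur test its norm is $1$, which gives $P\ge W$ on odd functions. The eigenvalue $1$ is simple by the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}.
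\end{proof}

\subsection{A linear problem with a constant source}

The next result is our substitute for uniqueness in the initial value problem. It is important that the constant $d$ is not prescribed.

\begin{proposition}\label{ivp}
Let $W\in\W$, $\zeta\in X$ and $d\in\R$ satisfy
\begin{equation}\label{lin}
\zeta=G*(W\zeta)+d .
\end{equation}
If $\zeta(0)=0$, then $\zeta\equiv0$ and $d=0$.
\end{proposition}

\begin{proof}
Let $g=W\zeta$, and let $G_n$ be the sum of the terms with $j\le n$ in the series for $G$.

We first check that $\zeta$ has locally bounded variation. Write $\|f\|_*=\sup_x\int_x^{x+1}|f|$ and $\delta_\varepsilon f=f(\cdot+\varepsilon)-f$, and note that $\|k*f\|_*\le\|k\|_1\|f\|_*$. Choose $n$ with $\|G-G_n\|_1\|W\|_\infty\le\frac12$. We have
$$\delta_\varepsilon\zeta=(\delta_\varepsilon G_n)*g+(G-G_n)*\big(W\delta_\varepsilon\zeta+\zeta(\cdot+\varepsilon)\,\delta_\varepsilon W\big).$$
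Since $G_n$ and $W$ have bounded variation, $\|\delta_\varepsilon\zeta\|_*\le C|\varepsilon|+\frac12\|\delta_\varepsilon\zeta\|_*$. Hence $\zeta$, and so $g$, has locally bounded variation.

Now define
$$g_j^\pm(t):=a_j\int_0^\infty e^{-a_j\tau}g(t\pm\tau)\,d\tau,\qquad H(t):=\sum_{j\ge0}\pi_j\,g_j^+(t)\,g_j^-(t).$$
The series converges uniformly. From $(g_j^\pm)'=\pm a_j(g_j^\pm-g)$ we obtain
$$(g_j^+g_j^-)'=g\,(g_j^++g_j^-)'.$$
Thus the $n$-th partial sum of $H$ has derivative $2g\,\zeta_n'$, where
$$\zeta_n:=G_n*g+d=\frac12\sum_{j\le n}\pi_j(g_j^++g_j^-)+d .$$
As $\zeta_n\to\zeta$ uniformly and $g$ has locally bounded variation, we may pass to the limit in the Stieltjes integral. For $T>0$ we find
$$H(T)-H(0)=2\int_0^TW\zeta\,d\zeta=W(T)\zeta(T)^2-W(0)\zeta(0)^2-\int_0^T\zeta^2\,dW\ge W(T)\zeta(T)^2 ,$$
because $\zeta(0)=0$ and $W$ is nonincreasing. As $T\to\infty$ we have $H(T)\to g(\infty)^2/\A$. Since $g$ is even, $g_j^+(0)=g_j^-(0)$. Therefore
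$$\sum_{j\ge0}\pi_j\,g_j^+(0)^2=H(0)\le-W(\infty)\Big(1-\frac{W(\infty)}{\A}\Big)\zeta(\infty)^2\le0 .$$
So $\int_0^\infty e^{-2j\tau}e^{-\sigma\tau}g(\tau)\,d\tau=0$ for all $j\ge0$. The Weierstrass theorem in the variable $e^{-2\tau}$ gives $g\equiv0$. Hence $\zeta\equiv d$, and $d=\zeta(0)=0$.
\end{proof}

\begin{corollary}\label{alt}
Let $W\in\W$. The even part of $\Ker L_W$ has dimension at most one, and its nonzero elements do not vanish at $0$. If \eqref{lin} has a solution $\zeta\in X$ for some $d\neq0$, then the even part of $\Ker L_W$ is trivial.
\end{corollary}

\begin{proof}
By Proposition \ref{ivp}, the map $(\zeta,d)\mapsto\zeta(0)$ is injective on the space of solutions of \eqref{lin}. So this space has dimension at most one. By Lemma \ref{decay} it contains $(\varphi,0)$ for every even $\varphi\in\Ker L_W$.
\end{proof}

\subsection{An oscillation estimate}

The following lemma adapts the nodal domain argument of \cite{FL} and \cite[Section 5]{FLS}; compare also \cite[Section 2.2]{ABQ}.

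\begin{lemma}\label{osc}
Let $W\in\W$, and suppose that $L_W$ has Morse index at most one on $H^s(\R)$. If $f\in\Ker L_W$, there are no points $t_1<t_2<t_3<t_4$ at which $f$ takes strictly alternating signs.
\end{lemma}

\begin{proof}
Let $F=|x|^{-\sigma}f(\ln|x|)\in\dot H^s_{\rm rad}(\R^N)$ and $V=|x|^{-2s}W(\ln|x|)$. Let $E(x,y)$ be the extension of $F$ to $\R^{N+1}_+$ given by \cite{CS}. It is radial in $x$, real analytic for $y>0$, and continuous up to the boundary points with $x\neq0$. For $Z$ in the homogeneous energy space, radial in $x$, put
$$\mathcal F(Z)=d_s\iint_{\R^{N+1}_+}y^{1-2s}|\nabla Z|^2\,dx\,dy-\int_{\R^N}V\,Z(x,0)^2\,dx .$$
Here $d_s$ is the constant for which the first term is at least $\|(-\Delta)^{s/2}Z(\cdot,0)\|_2^2$, with equality exactly when $Z$ is the extension of its trace. By \eqref{iso}, $E$ is orthogonal to every such $Z$ for the bilinear form of $\mathcal F$. The connected components $D$ of $\{E\neq0\}$ are invariant under rotations of $x$. Testing with $E\mathbf 1_D$, which belongs to the energy space, we get $\mathcal F(E\mathbf 1_D)=0$.

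Suppose that four such points exist. Let $D_i$ be the component that contains the points with $|x|$ close to $e^{t_i}$ and $y$ close to $0$. If $D_1=D_3$ and $D_2=D_4$, then in the half-plane of the variables $(|x|,y)$ there are two disjoint arcs, one joining $(e^{t_1},0)$ to $(e^{t_3},0)$ and the other joining $(e^{t_2},0)$ to $(e^{t_4},0)$. This is impossible, so there are at least three components.

Let $Z$ be a nontrivial linear combination of the functions $E\mathbf 1_D$ belonging to two of them. Then $\mathcal F(Z)=0$. Since $Z$ vanishes on a third component, it is not analytic, so it is not the extension of its trace. Hence
$$\|(-\Delta)^{s/2}Z(\cdot,0)\|_2^2-\int_{\R^N}V\,Z(x,0)^2\,dx<0 .$$
By \eqref{iso}, $L_W$ is negative definite on a two-dimensional space, a contradiction.
\end{proof}

\subsection{On the second even eigenvalue}

We can now prove that, when $b\le0$, Morse index one implies non-degeneracy.

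\begin{proposition}\label{nondeg}
Let $(w,b)\in\Sol$ with $b\le0$, and let $W=W[w]$. If $\lambda_2(W)\ge0$, then $\Ker L_W$ contains no nonzero even function. In particular $\lambda_2(W)>0$.
\end{proposition}

\begin{proof}
Since $b\le0$, we have $w(\infty)=b$. We set
$$c=-b\ge0,\qquad v=w+c,\qquad \rho=w_+^p,\qquad \psi=-v'.$$
Then $v=G*\rho>0$, $v(\infty)=0$ and $\rho'=-W\psi$. By Lemmas \ref{decay} and \ref{odd}, the functions $\psi$, $v$ and $\rho$ decay exponentially. Suppose that $\varphi\in\Ker L_W$ is even and nonzero. By Corollary \ref{alt} we may assume that $\varphi(0)>0$.

\smallskip\noindent\emph{Step 1: two orthogonality relations.}
Since $\varphi=G*(W\varphi)$, for every $f\in L^2(\R)$ we have
\begin{equation}\label{dual}
\int_\R W\varphi\,(G*f)=\int_\R\varphi f .
\end{equation}
The choice $f=\rho$ gives
\begin{equation}\label{o1}
\int_\R\varphi\,(Wv-\rho)=0 .
\end{equation}
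Next, $\widehat{tv'}=-(\xi\hat v)'$ and $\hat v=\hat\rho/\Theta$, so that
$$\widehat{tv'}=\frac1\Theta\Big(\widehat{t\rho'}+\frac{\xi\Theta'}{\Theta}\,\hat\rho\Big).$$
By Lemma \ref{kernel} ii), this means $tv'=G*(W\,tv'+2s\rho-m*\rho)$. Then \eqref{dual} gives $\int\varphi\,(m*\rho)=2s\int\varphi\rho$. Since $m*v=G*(m*\rho)$, it also gives $\int\varphi\,W(m*v)=\int\varphi\,(m*\rho)$. Combining these two identities with \eqref{o1}, we obtain
\begin{equation}\label{o2}
\int_\R\varphi\,\big[m*\rho+W\,(m*v)-2s(\rho+Wv)\big]=0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the quotient $q:=\varphi/\psi$ is nonincreasing and nonconstant on $(0,\infty)$.}
The function $q$ is continuous. The function $Wv-\rho=w_+^{p-1}\big((p-1)w+pc\big)$ is nonnegative, and it is positive near $0$. So \eqref{o1} shows that $q(t_0)<0$ for some $t_0>0$, while $q>0$ near $0$. By hypothesis and Lemma \ref{odd} iii), $L_W$ has Morse index at most one on $H^s(\R)$. Thus Lemma \ref{osc} applies to $f_k=\varphi-k\psi$ for every $k\in\R$. Note that $f_k(0)>0$ and that
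$$f_k(t)=\psi(t)\,(q(t)-k),\qquad f_k(-t)=\psi(t)\,(q(t)+k)\qquad\mbox{for }t>0 .$$

Suppose that $q(t_1)<k<q(t_2)$ for some $k$ and some $0<t_1<t_2$. There are three cases.
\begin{itemize}
\item If $k\le0$, then $f_k$ alternates in sign at $-t_0,0,t_1,t_2$.
\item If $k>0$ and $t_0>t_2$, then $f_k$ alternates in sign at $0,t_1,t_2,t_0$.
\item If $k>0$ and $t_0<t_2$, then $f_0$ alternates in sign at $-t_0,0,t_0,t_2$.
\end{itemize}
Each case contradicts Lemma \ref{osc}.

\smallskip\noindent\emph{Step 3: a symmetrization.}
Let $M(t)=\int_0^tm$. This function is odd and strictly increasing, and $M<s$. We have
$$v(x)=\int_0^\infty\mathbf 1_{(-y,y)}(x)\,\psi(y)\,dy,\qquad \rho(x)=\int_0^\infty\mathbf 1_{(-y,y)}(x)\,W(y)\psi(y)\,dy,$$
and $m*\mathbf 1_{(-y,y)}(x)=M(x+y)-M(x-y)$. Hence, for $a\ge0$,
\begin{align*}
J(a)&:=\int_a^\infty\psi\,\big[m*\rho+W\,(m*v)\big]\,dx\\
&=\int_a^\infty\!\!\int_0^\infty\psi(x)\psi(y)\,\big(W(x)+W(y)\big)\,\big[M(x+y)-M(x-y)\big]\,dy\,dx .
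\end{align*}
On the square $\{x,y>a\}$ the term with $M(x-y)$ is antisymmetric, so it integrates to zero. This is the reason for combining $m*\rho$ with $W(m*v)$. On $\{0<y<a<x\}$ the integrand is nonnegative, and it is positive for small $y$. Therefore $J(0)=I(0)$ and $J(a)>I(a)$ for $a>0$, where
$$I(a):=2\int_a^\infty\!\!\int_a^\infty W(x)\psi(x)\,\psi(y)\,M(x+y)\,dy\,dx .$$
For any finite measure, the mean of an increasing function over $(a,\infty)$ is at least its mean over $(0,\infty)$. We apply this first to the measure $\psi\,dy$ and then to $W\psi\,dx$. Their masses on $(a,\infty)$ are $v(a)$ and $\rho(a)$, so we get
$$I(a)\ge2\kappa\,\rho(a)v(a),\qquad \kappa:=\frac{I(0)}{2\rho(0)v(0)}\in(0,s).$$
Consequently
\begin{equation}\label{J}
J(0)=2\kappa\,\rho(0)v(0),\qquad J(a)>2\kappa\,\rho(a)v(a)\quad\mbox{for }a>0 .
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
We have $(\rho v)'=-\psi(\rho+Wv)$ and $\int_a^\infty\psi\rho=\rho(a)(v(a)-c)/(p+1)$. Thus
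$$\int_a^\infty\psi\,(\rho+Wv)=\rho(a)v(a),\qquad \int_a^\infty\psi\,(Wv-\rho)=\gamma(a)\,\rho(a)v(a),$$
where
$$\gamma(a):=\frac{p-1+2c/v(a)}{p+1}.$$
Since $c\ge0$, we have $\gamma(a)\ge\gamma(0)>0$. Consider the bounded even function
$$g:=m*\rho+W\,(m*v)-2s(\rho+Wv)+\frac{2(s-\kappa)}{\gamma(0)}\,(Wv-\rho).$$
By \eqref{o1} and \eqref{o2}, $\int_0^\infty\varphi g=0$. On the other hand,
$$D(a):=\int_a^\infty\psi g=J(a)-2\kappa\,\rho(a)v(a)+2(s-\kappa)\Big(\frac{\gamma(a)}{\gamma(0)}-1\Big)\rho(a)v(a).$$
By \eqref{J}, $D(0)=0$ and $D(a)>0$ for all $a>0$.

By Step 2, we have $|q(a)D(a)|\le\|g\|_\infty\int_0^a|\varphi|$ for small $a$, and $|q(a)D(a)|\le\|g\|_\infty\int_a^\infty|\varphi|$ for $a\ge t_0$. So $qD$ tends to zero at $0$ and at $\infty$. Integrating by parts,
$$0=\int_0^\infty\varphi g=-\int_0^\infty q\,dD=\int_0^\infty D\,dq<0 ,$$
because $q$ is nonincreasing and nonconstant. This contradiction proves the proposition.
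\end{proof}

\section{Uniqueness}

\subsection{The local branch}

We parametrize $\Sol$ by the height $w(0)$. This can be done whether or not $L_{W[w]}$ is degenerate.

\begin{lemma}\label{local}
The map $(w,b)\mapsto w(0)$ is injective on $\Sol$. Its image is an open subset of $(k_*,\infty)$, and its inverse is of class $C^1$ with values in $X\times\R$.
\end{lemma}

\begin{proof}
If $(w_1,b_1),(w_2,b_2)\in\Sol$, then $W[w_1,w_2]\in\W$. Injectivity therefore follows from \eqref{secant} and Proposition \ref{ivp}. The image lies in $(k_*,\infty)$ by Lemma \ref{odd} i). The map
$$\Phi:X\times\R\to X\times\R,\qquad\Phi(w,b)=\big(w-G*w_+^p-b,\ w(0)\big),$$
is of class $C^1$. At a point of $\Sol$, with $W=W[w]$, its derivative is
$$(\zeta,d)\mapsto\big(\zeta-G*(W\zeta)-d,\ \zeta(0)\big).$$
The operator $\zeta\mapsto G*((W-W(\infty))\zeta)$ is compact on $X$ by the Arzel\`a--Ascoli theorem. So the derivative is a compact perturbation of $(\zeta,d)\mapsto(\zeta-W(\infty)\,G*\zeta,\ d)$, which is invertible since $W(\infty)<\A$. The derivative is injective by Proposition \ref{ivp}, and hence it is an isomorphism. We conclude by the inverse function theorem, since being nonconstant and satisfying $w(\infty)<k_*$ are open conditions in $X$.
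\end{proof}

\subsection{Global continuation}

\begin{proposition}\label{global}
If $\Sol\neq\emptyset$, then $\Sol$ is a $C^1$ curve $\{(w_h,b(h)):h>k_*\}$ with $w_h(0)=h$. As $h\downarrow k_*$, we have $w_h\to k_*$ in $X$ and $b(h)\to\beta(k_*)>0$.
\end{proposition}

\begin{proof}
Let $(w_n,b_n)\in\Sol$ with $h_n:=w_n(0)\to h\in[k_*,\infty)$, and put $\omega_n=w_n(\infty)<k_*$. By Lemma \ref{odd} i),
$$\beta(h_n)\le b_n=\beta(\omega_n)<\beta(k_*).$$
If $h=k_*$, it follows that $b_n\to\beta(k_*)$ and $\omega_n\to k_*$. Then $w_n\to k_*$ uniformly, since $\omega_n\le w_n\le h_n$. This proves the last assertion. By Lemma \ref{local} and connectedness, it remains to show that $h$ is the height of an element of $\Sol$ when $h>k_*$.

The sequences $b_n$ and $\omega_n$ are bounded. So $w_n$ is uniformly bounded, and it is equicontinuous by \eqref{Eb}. Along a subsequence, $b_n\to b$ and $w_n\to w$ locally uniformly. The limit $w$ is even, nonincreasing on $[0,\infty)$ and bounded, it solves \eqref{Eb}, and $w(0)=h$. Let $\omega=w(\infty)$. If $\omega<k_*$, then $(w,b)\in\Sol$ and we are done.

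Suppose that $\omega\ge k_*$. By Lemma \ref{odd} iii) and dominated convergence, every odd $f\in H^s(\R)$ satisfies
$$\langle Pf,f\rangle\ge p\int_\R w^{p-1}f^2\ge p\,\omega^{p-1}\int_\R f^2 .$$
Taking $\hat f$ concentrated near $0$, we find $p\,\omega^{p-1}\le\A$, so $\omega=k_*$. Then $y:=w-k_*$ is nonnegative and tends to zero at infinity. By convexity,
$$y=G*(w^p-k_*^p)\ge\A\,G*y .$$
Moreover
$$\int_{-R}^R(y-\A\,G*y)=\A\int_\R G(\tau)\Big(\int_{-R}^Ry-\int_{-R-\tau}^{R-\tau}y\Big)d\tau .$$
The bracket is bounded by $2|\tau|\,\|y\|_\infty$ and tends to zero as $R\to\infty$. So the right-hand side tends to zero, and hence $y=\A\,G*y$. At the maximum point $t=0$ this forces $y$ to be constant, so $y\equiv0$. This contradicts $h>k_*$.
\end{proof}

\subsection{The Morse index of the lowest solution}

From now on we assume that \eqref{Q} has a positive solution. By Lemma \ref{sym}, the positive solutions are exactly the translates of the functions $w_h$ with $b(h)=0$. By Proposition \ref{global}, the function $b$ has a smallest zero $h_0>k_*$, and $b>0$ on $(k_*,h_0)$. Let $Q:=w_{h_0}$.

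\begin{proposition}\label{index}
We have $\lambda_2(W[Q])\ge0$.
\end{proposition}

\begin{proof}
We extend the curve to $0\le h\le k_*$ by the constant solutions $w_h\equiv h$, with $b(h)=\beta(h)$. By Proposition \ref{global}, this gives a continuous path $[0,h_0]\ni h\mapsto w_h\in X$ of solutions of \eqref{Eb}. It joins $0$ to $Q$, and $b(h)>0$ for $0<h<h_0$. Put
$$W_h:=W[Q,w_h].$$
These potentials are even and nonincreasing on $[0,\infty)$. Since $Q(\infty)=0$ and $w_h(\infty)\le k_*$, we have $W_h(\infty)=w_h(\infty)_+^{p-1}\le\A/p$. So $h\mapsto W_h$ is a continuous path in $\W$ from $W_0=Q^{p-1}$ to $W_{h_0}=W[Q]$.

Since $Q=G*(W_0Q)$ and $Q>0$, the Schur test gives $\|\sqrt{W_0}\,P^{-1}\sqrt{W_0}\|\le1$, that is, $L_{W_0}\ge0$. By Corollary \ref{alt}, the even kernel of $L_{W_0}$ has dimension at most one. Hence $\lambda_2(W_0)>0$.

For $0<h<h_0$, formula \eqref{secant} shows that $Q-w_h$ solves \eqref{lin} with $W=W_h$ and $d=-b(h)\neq0$. By Corollary \ref{alt}, $L_{W_h}$ has no even kernel, so $\lambda_2(W_h)\neq0$. By continuity, $\lambda_2(W_h)>0$ on $[0,h_0)$. The result follows on letting $h\uparrow h_0$.
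\end{proof}

\subsection{Proof of Theorems \ref{T2} and \ref{T3}}

Write $\Lambda(h)=\lambda_2(W[w_h])$ for $h>k_*$. We claim that
\begin{equation}\label{step}
b(h)\le0\ \mbox{ and }\ \Lambda(h)\ge0\qquad\Longrightarrow\qquad\Lambda(h)>0\ \mbox{ and }\ b'(h)\neq0 .
\end{equation}
The first conclusion is contained in Proposition \ref{nondeg}. For the second, note that $\chi=\partial_hw_h\in X$ satisfies
$$\chi=G*(W[w_h]\chi)+b'(h),\qquad\chi(0)=1 .$$
If $b'(h)=0$, then by Lemma \ref{decay} $\chi$ is a nonzero even element of $\Ker L_{W[w_h]}$. This is excluded by Proposition \ref{nondeg}.

By Proposition \ref{index}, \eqref{step} applies at $h_0$. As $b>0$ to the left of $h_0$, we get $b'(h_0)<0$ and $\Lambda(h_0)>0$. Let $(h_0,h_1)$ be the maximal interval on which $b<0$ and $\Lambda>0$. By \eqref{step}, $b'$ does not vanish there, so $b'<0$. If $h_1$ were finite, we would have $b(h_1)<0$ and $\Lambda(h_1)\ge0$. Then $\Lambda(h_1)>0$ by \eqref{step}, against maximality. Hence $b<0$ on $(h_0,\infty)$, and $h_0$ is the only zero of $b$. Every positive solution of \eqref{Q} is therefore a translate of $Q$. Together with Lemma \ref{odd} ii), this proves Theorem \ref{T3}.

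Lemma \ref{decay} with $W=Q^{p-1}$ gives $Q\in H^s(\R)$. Since
$$\langle\widehat{\mathfrak L}_QQ,Q\rangle=(1-p)\int_\R Q^{p+1}<0,$$
we have $\lambda_1(W[Q])<0<\lambda_2(W[Q])$. So on even functions $\widehat{\mathfrak L}_Q$ has Morse index one and trivial kernel. On odd functions it is nonnegative with kernel $\Span\{Q'\}$, by Lemma \ref{odd} iii). This proves Theorem \ref{T2}.\qed

\subsection{Proof of Theorems \ref{T1} and \ref{T4}}

Let $U$ be a positive radial solution of \eqref{P}. By \eqref{Riesz} and the continuity of $U$ at the origin, $Q(t)=e^{\sigma t}U(e^t)$ is a positive solution of \eqref{Q}. Scalings of $U$ correspond to translations of $Q$, so Theorem \ref{T4} follows from Theorem \ref{T3}. We also have
$$|x|^\alpha U^{p-1}=|x|^{-2s}Q^{p-1}(\ln|x|),\qquad z=|x|^{-\sigma}Q'(\ln|x|).$$
By \eqref{iso}, the form of $\mathfrak L_U$ on $\dot H^s_{\rm rad}(\R^N)$ corresponds to $|\mathbb S^{N-1}|$ times the form of $\widehat{\mathfrak L}_Q$ on $H^s(\R)$. So Theorem \ref{T1} follows from Theorem \ref{T2}.\qed

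\section{The non-radial kernel}

In this section we prove Theorem \ref{T5}. Let $\mathcal I$ be the open interval of exponents $p=p^*_{\alpha,s}$ with $-2s<\alpha<\alpha^*$. For $p\in\mathcal I$, let $Q_p$ be the unique even positive solution of \eqref{Q}, and put $V_p=pQ_p^{p-1}$.

Denote by $\Theta_\ell$, $P_\ell$ and $G_\ell$ the objects obtained when $N$ is replaced by $N+2\ell$, that is, $\sigma$ by $\sigma+\ell$. On the functions $|x|^{-\sigma}f(\ln|x|)Y(x/|x|)$ with $Y\in\mathcal Y_\ell$, the form of $(-\Delta)^s$ is that of $P_\ell$, and orthogonal harmonics do not interact (see \cite{DG,ACDFGW}). It is therefore enough to study the operators $L^{(\ell)}:=P_\ell-V_p$ on $L^2(\R)$ for $\ell\ge1$.

\subsection{At most one degree is degenerate}

The series for the logarithmic derivative of $\Gamma$ gives, with $\nu$ as in \eqref{nu},
$$\partial_\sigma\ln\Theta(\xi)=2\int_0^\infty\nu(t)\cos(\xi t)\,dt .$$
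This quantity is positive for every real $N\ge2$. Indeed, $e^{-(N/2-1)|t|}$ is the Fourier transform of a probability measure, and the Fourier transform of $\sinh(st)/\sinh t$ is $\pi\sin(\pi s)/(\cosh\pi\xi+\cos\pi s)>0$. So $\Theta_\ell(\xi)$ is strictly increasing in $\ell$, and the forms $L^{(\ell)}$ increase strictly with $\ell$.

By Theorem \ref{T2}, the second min-max value of $L^{(0)}$ on $L^2(\R)$ is $0$. Hence, for $\ell\ge1$, $L^{(\ell)}$ has at most one nonpositive eigenvalue, counted with multiplicity. If $L^{(\ell)}$ has a kernel, then $0$ is its lowest eigenvalue. By the Perron--Frobenius theorem applied to $\sqrt{V_p}\,P_\ell^{-1}\sqrt{V_p}$, the kernel is then spanned by a positive even function. In that case $L^{(\ell')}$ has trivial kernel for all $\ell'>\ell$.

Let $\Sigma$ be the set of $\alpha\in(-2s,\alpha^*)$ for which some $L^{(\ell)}$ with $\ell\ge1$ has a kernel. We have proved i) and ii). By \cite[Theorems 1.1 and 1.2]{MN}, $\Sigma$ contains no negative $\alpha$.

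\subsection{The exceptional set is discrete}

We first show that $p\mapsto V_p\in X$ is real analytic. For $\theta>0$, let $X_\theta$ be the Banach space of even continuous functions $f$ with norm $\sup e^{\theta|t|}|f(t)|$. Let $\mathcal O\subset X_\sigma$ be the open set on which $\inf e^{\sigma|t|}f(t)>0$. The solutions of \eqref{P} are continuous and positive at the origin, and $Q_p$ is even, so $Q_p\in\mathcal O$.

Fix $p_0>1$. Writing
$$f^p=e^{-p\sigma|t|}\exp\big(p\ln(e^{\sigma|t|}f)\big),$$
we see that $(p,f)\mapsto f^p$ is analytic from $(p_0,\infty)\times\mathcal O$ to $X_{p_0\sigma}$. Since $G\in L^1$ and $G(t)\le Ce^{-\sigma|t|}$ for $|t|\ge1$, convolution with $G$ maps $X_{p_0\sigma}$ boundedly into $X_\sigma$. So $(p,f)\mapsto f-G*f^p\in X_\sigma$ is analytic. Its derivative in $f$ at $(p,Q_p)$ is $\zeta\mapsto\zeta-G*(V_p\zeta)$.

This operator is invertible on $X$, by Theorem \ref{T2}, Lemma \ref{decay} and the Fredholm alternative. It is also invertible on $X_\sigma$. Indeed, let $\zeta\in X$ satisfy $\zeta=g+G*(V_p\zeta)$ with $g\in X_\sigma$. Since $V_p\le Ce^{-(p-1)\sigma|t|}$, each use of this equation improves the exponential rate of decay of $\zeta$ by a fixed amount, until the rate $\sigma$ is reached. The analytic implicit function theorem and Theorem \ref{T3} now show that $p\mapsto Q_p\in\mathcal O$ is analytic on $\mathcal I$. So is $p\mapsto V_p\in X$.

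For fixed $\ell\ge1$, the operators $K_p:\zeta\mapsto G_\ell*(V_p\zeta)$ form an analytic family of compact operators on $X$. By the previous subsection and Lemma \ref{decay} in dimension $N+2\ell$, $L^{(\ell)}$ has a kernel exactly when $1$ is an eigenvalue of $K_p$. This does not happen for $\alpha<0$. By the analytic Fredholm theorem, the values of $p$ for which it happens have no accumulation point in $\mathcal I$. Moreover $L^{(\ell)}\ge\Theta_\ell(0)-\|V_p\|_\infty$ and $\Theta_\ell(0)\to\infty$. So only finitely many degrees matter on a compact subset of $\mathcal I$, and $\Sigma$ has no accumulation point in $[0,\alpha^*)$.

Finally, let $s\ge\frac12$, so that $\mathcal I=(1,\infty)$. At $\alpha=0$ the derivatives $\partial_iU$ belong to the kernel, so the degree $\ell=1$ occurs. For $\ell\ge2$, the bottom of the spectrum of $L^{(\ell)}$ is then positive at $\alpha=0$. It is negative when $p>\sup_\xi\Theta_\ell/\Theta$, because
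$$\langle L^{(\ell)}Q_p,Q_p\rangle=\frac1{2\pi}\int_\R(\Theta_\ell-p\,\Theta)\,|\hat Q_p|^2\,d\xi .$$
By continuity it vanishes for some $\alpha>0$, and there it is an eigenvalue. This completes the proof of Theorem \ref{T5}.\qed

\end{document}
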